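\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{\textbf{H}\hspace{-3pt}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Try}{\textsc{Try}}
\newcommand{\Hyp}[1]{\textbf{H}\ref{#1}}

\title{The volume radius of a centered convex body\\ from $d^{2+o(1)}$ membership queries}
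\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We approximate the volume of a convex body in $\R^d$ within a factor $(1+\epsilon)^d$ using $d^{2+o(1)}$ membership queries. The body may be in any linear position. It only has to be roughly centered, as every origin-symmetric body is. Earlier algorithms first round the body and use at least of order $d^3$ queries. Ours nests unadjusted Langevin chains, so that a preconditioner can be learned during the run without biasing the result. We also prove that $\Omega(d^2/\log d)$ queries are necessary for roughly centered bodies. The exponent $2$ is therefore optimal.
\end{abstract}

\noindent\textbf{MSC:} Primary 68W20, 52A38; secondary 65C05, 68Q17.\\
\textbf{Keywords:} volume radius, membership oracle, Langevin algorithm, query complexity.

\section{Introduction}\label{sec:intro}

Let $K\subset\R^d$, $d\ge2$, be a convex body given by a membership oracle. Its volume radius is the radius of the Euclidean ball of the same volume. Estimating this radius within a factor $1+\epsilon$ amounts to estimating $\Vol(K)$ within a factor $(1+\epsilon)^d$. We ask how many queries this requires.

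This is the scale on which volume is measured in asymptotic convex geometry, and it corresponds to the free energy per degree of freedom in statistical physics. For deterministic algorithms the answer is known. Exponentially many queries are necessary \cite{BF}, and $(1/\epsilon)^{O(d)}$ suffice for symmetric bodies \cite{DV}. Randomized algorithms need only polynomially many \cite{DFK}. However, the fastest ones begin by putting $K$ in nearly isotropic position. This takes about $d^3$ queries with the best known method, however coarse the required accuracy. We show that for roughly centered bodies this step can be avoided, and that the right exponent is $2$.

The rest of this section describes the algorithm, states the two main theorems and compares them with the literature. Section~\ref{sec:analysis} contains the analysis of the algorithm and Section~\ref{sec:lower} the lower bound. The remaining proofs are in Section~\ref{sec:proofs}.

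\subsection*{Notations and conventions}

We write $|\cdot|$ for the Euclidean norm and $\mathrm B$ for its unit ball. For a positive semidefinite matrix $A$, set $|x|_A^2=\ps{x}{Ax}$. The gauge of $K$ is $U(x)=\inf\{t>0:x\in tK\}$, its polar is $K^\circ=\{g:\ps{g}{\cdot}\le U\}$, and its barycenter is $b_K$. The letter $G$, with or without an index, is a standard Gaussian vector, and $a_+=\max(a,0)$. The letters $c,C$ stand for positive universal constants which may change from line to line. Algorithms use exact real arithmetic and can draw uniform and Gaussian variables.

\subsection*{Presentation of the algorithm}

The algorithm is given numbers $R\ge1$ and $\varrho\ge0$ such that the following assumptions hold.

\begin{assumption}[$R$]\label{H:sandwich}
$\mathrm B\subset K\subset R\,\mathrm B$.
\end{assumption}

\begin{assumption}[$\varrho$]\label{H:center}
$-b_K\in\varrho K$.
\end{assumption}

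The cost will depend on $R$ only through $\log R$. Assumption \Hyp{H:center} is invariant under linear maps. It holds with $\varrho=0$ when $b_K=0$, and in particular when $K=-K$. It holds with $\varrho=1$ when the origin lies in $b_K+(K-b_K)/2$. Lemma~\ref{lem:center} below reduces \Hyp{H:center} to the following condition with $M\ge1$, under which we describe the algorithm.

\begin{assumption}[$M$]\label{H:asym}
$-K\subset MK$. In particular $|\ps gx|\le MU(x)$ for all $g\in K^\circ$ and $x\in\R^d$.
\end{assumption}

Let $\epsilon\in(0,1)$ and let $L\ge1$ be an integer. With $c_1$ a small universal constant, set
\begin{equation}\label{eq:param}
\Lambda=\log(Rd^2),\quad \delta=\frac{c_1\epsilon}{\Lambda},\quad
\eta^{-1}=\lceil 12^{L+1}M^2\delta^{-3}\rceil,\quad
\kappa=\lfloor(10d\Lambda)^{1/L}\rfloor+1 .
\end{equation}
The body is accessed through \emph{subgradient calls}. A call at $x$ returns a vector $g$ such that
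\begin{equation}\label{eq:oracle}
g\in K^\circ,\qquad U(x)\le(1+\eta)\ps gx .
\end{equation}

\paragraph{Annealing.} Let $J=\lceil\Lambda/\delta\rceil$ and $\sigma_j=\e^{j\delta}/d$. For $0\le j<J$ we compute an estimate $\hat u_j$ of the mean of $U$ under the density proportional to $\exp\{-U(x)-|x|^2/(2\sigma_j^2)\}$. The output is the thermodynamic integration estimator (see \cite{GM})
\begin{equation}\label{eq:estimator}
\hat V=\frac{(2\pi\sigma_J^2)^{d/2}}{d!}\exp\Big(-\delta\sum_{j=0}^{J-1}\hat u_j\Big).
\end{equation}

\paragraph{Preconditioners.} Fix $j$ and write $\sigma=\sigma_j$. Set
\[
s_\ell=\eta d\kappa^\ell\quad(0\le\ell\le L),\qquad N=\kappa\eta^{-5},\qquad
m=\lceil\log_2\kappa\rceil+1,\qquad \omega_t=\frac{2(N-t)}{N(N+1)} ,
\]
so that $\sum_{t=0}^{N-1}\omega_t=1$. To a sequence $\Cc=(g_1,\dots,g_k)$ in $K^\circ$ associate the matrix
\[
A(\Cc)=s_L\sigma^{-2}\Id+\sum_{i=1}^kg_ig_i^{\mathrm T}.
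\]
We call $\Cc$ a \emph{list} if $|g_i|_{A(g_1,\dots,g_{i-1})^{-1}}>1$ for all $i$. Lists have length at most $10d\Lambda$ (Lemma~\ref{lem:cost}).

The natural plan is to run a Langevin chain preconditioned by $A(\Cc)$ for about $d$ steps, appending to $\Cc$ every subgradient that is too long. The difficulty is that the preconditioner then depends on the past of the chain, which may bias it. Restarting after each change removes the bias but multiplies the cost by $d$. We use instead $L$ levels of nested chains. Each chain keeps its preconditioner fixed, leaves new vectors to the levels below, and restarts only when so many have accumulated that they pay for the restart.

\paragraph{The recursion.} The two procedures below take a point $z$, a list $\Cc_0$ and a list $\Cc$ extending $\Cc_0$. They use fresh randomness at each invocation. Each either \emph{answers} with a pair $(p,u)\in\R^d\times\R$ or \emph{fails}. Throughout,
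\[
A_0=A(\Cc_0),\qquad A=A(\Cc),\qquad \Sigma=s_\ell A_0^{-1}.
\]

\medskip\noindent
$\Solve_\ell(z,\Cc_0,\Cc)$. While $\Cc$ exceeds $\Cc_0$ by fewer than $\kappa^\ell$ vectors, run a batch of $m$ independent copies of $\Try_\ell(z,\Cc_0,\Cc)$.
\begin{itemize}
\item If all of them answer, stop and return the first answer together with $\Cc$.
\item Otherwise replace $\Cc$ by the list returned by the first copy that failed.
\end{itemize}
If the loop ends without an answer, fail and return $\Cc$.

\medskip\noindent
$\Try_0(z,\Cc_0,\Cc)$, where necessarily $\Cc=\Cc_0$. Make a subgradient call at $x=z+\Sigma^{1/2}G$ and obtain $g$. If $|g|_{A^{-1}}\le1$, answer $(g,\ps gx)$. Otherwise fail and return $\Cc$ with $g$ appended.

\medskip\noindent
$\Try_\ell(z,\Cc_0,\Cc)$ for $\ell\ge1$. Set
\[
\Sigma'=s_{\ell-1}A^{-1},\quad Q=(\Sigma-\Sigma')^{-1},\quad h=\eta^2s_{\ell-1},\quad
x_0=A^{-1}A_0z,\quad \Cc'=\Cc .
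\]
For $t=0,\dots,N-1$, run $\Solve_{\ell-1}(x_t,\Cc,\Cc')$ and replace $\Cc'$ by the list it returns. If it fails, fail and return $\Cc'$. If it answers $(p_t,u_t)$, set
\begin{equation}\label{eq:ula}
x_{t+1}=x_t-hA^{-1}\{p_t+Q(x_t-z)\}+\sqrt{2h}\,A^{-1/2}G_t .
\end{equation}
After the last step, answer
\begin{equation}\label{eq:answer}
p=\sum_{t=0}^{N-1}\omega_t\Big\{Q(z-x_t)-A_0\frac{x_{t+1}-x_t}{h}\Big\},\qquad
u=\sum_{t=0}^{N-1}\omega_tu_t .
\end{equation}

\medskip
Finally, $\hat u_j$ is the second component of the answer of $\Solve_L(0,\emptyset,\emptyset)$. This algorithm is used when
\begin{equation}\label{eq:large-d}
3\cdot4^L\kappa^{L-1}\le\eta^4d .
\end{equation}
Otherwise $d$ is so small that the algorithm of \cite{LV} already meets the bound below.

\begin{theorem}\label{thm:upper}
Assume \Hyp{H:sandwich}$(R)$ and \Hyp{H:center}$(\varrho)$. For every $\epsilon\in(0,1)$ and every integer $L\ge1$, there is a randomized algorithm whose output satisfies
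\begin{equation}\label{eq:goal}
(1+\epsilon)^{-d}\Vol(K)\le\hat V\le(1+\epsilon)^d\Vol(K)
\end{equation}
with probability at least $3/4$, and which makes at most
\begin{equation}\label{eq:bound}
d^{2+1/L}\big\{2^L(1+\varrho)\Lambda/\epsilon\big\}^{CL}
\end{equation}
membership queries. Its number of arithmetic operations is polynomial in \eqref{eq:bound}.
\end{theorem}

If $\varrho$, $\log R$ and $1/\epsilon$ are polylogarithmic in $d$, the choice $L=\lceil(\log d)^{1/3}\rceil$ gives
\[
d^2\exp\{O((\log d)^{2/3})\}=d^{2+o(1)}
\]
queries. For the same range of $\varrho$ and $R$, a constant $L$ shows that for each $a>0$ there is $a'>0$ such that $O(d^{2+a})$ queries give the volume within a factor $\exp(d^{1-a'})$. Taking a median of independent runs raises the success probability as usual.

\begin{theorem}\label{thm:lower}
Let $d$ be large enough and $\epsilon=1/20$. Suppose that a randomized algorithm satisfies \eqref{eq:goal} with probability at least $3/4$ for every $K$ satisfying \Hyp{H:sandwich}$(6d)$ and \Hyp{H:center}$(3)$. Then it makes at least $c\,d^2/\log d$ membership queries in the worst case.
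\end{theorem}

The two theorems determine the exponent for every fixed $\varrho\ge3$ and $\epsilon\le1/20$. Two questions remain open. We do not know whether \Hyp{H:center} can be dropped from Theorem~\ref{thm:upper}. Also, the bodies used for Theorem~\ref{thm:lower} satisfy $-K\subset3K$ but are not symmetric, so the lower bound is not proved for $\varrho=0$.

We now turn to earlier work. The annealing algorithm of \cite{LV} computes the volume within a constant factor using $d^4$ queries, where from here on logarithmic factors are omitted. Gaussian cooling \cite{CV} needs $d^3$ queries for well-rounded bodies. The cost of rounding was reduced to $d^{3.5}$ in \cite{JLLV} and to $d^3$ in \cite{LPST}. The latter paper also proves that isotropic rounding of a general body requires $d^3$ queries. Sampling from a cold start is possible with $d^{2.5}$ queries \cite{KV}, provided the body is already nearly isotropic. We know of no subcubic bound for \eqref{eq:goal} in the literature for bodies in arbitrary linear position, even symmetric ones.

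As for lower bounds, $\Omega(d^2/\log d)$ was proved in \cite{RV} for approximation within a constant factor, which is a much stronger requirement than \eqref{eq:goal}. Nearly quadratic bounds for optimization were obtained recently in \cite{Kerger,Vempala}, and \cite{Vempala} also treats sampling and volume estimation. Our proof uses the product structure of transcripts from \cite{RV} and, as in \cite{Kerger}, the uncertainty that remains in a sum of hidden rows.

Several ingredients of the algorithm are known. Averages of unadjusted Langevin chains along a Gaussian annealing are used for normalizing constants in \cite{BDM}. Langevin chains for Lipschitz potentials are analysed by telescoping a squared distance in \cite{DMM}. Bounding the number of rank-one updates by a determinant is standard in online optimization \cite{HAK}. Splitting a target through a Gaussian auxiliary variable underlies the proximal sampler \cite{LST}. What is new, to our knowledge, is the nesting of chains with different preconditioners and the invariant of Proposition~\ref{prop:main} that controls it.

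\section{Theoretical analysis of the algorithm}\label{sec:analysis}

\subsection{Two reductions}

The first lemma passes from \Hyp{H:center} to \Hyp{H:asym}. The second is a version of the reduction of \cite{LSV}. Both are proved in Section~\ref{sec:proof-reductions}.

\begin{lemma}\label{lem:center}
Assume \Hyp{H:sandwich}$(R)$ and \Hyp{H:center}$(\varrho)$, and let $M=\varrho+4(1+\varrho)/\epsilon$. Then $K'=K\cap(-MK)$ satisfies \Hyp{H:sandwich}$(R)$ and \Hyp{H:asym}$(M)$, and $\Vol(K')\ge\e^{-\epsilon d/4}\Vol(K)$.
\end{lemma}

\begin{lemma}\label{lem:oracle}
Assume \Hyp{H:sandwich}$(R)$ and let $\eta,\beta\in(0,1)$. For any $x$, a vector satisfying \eqref{eq:oracle} with probability at least $1-\beta$ can be computed with $Cd\log\{dR/(\eta\beta)\}$ membership queries.
\end{lemma}

\subsection{Cost and accuracy of the recursion}

In this subsection we assume \Hyp{H:sandwich}$(R)$, \Hyp{H:asym}$(M)$ and \eqref{eq:large-d}, and that every subgradient call satisfies \eqref{eq:oracle}. Then $\eta\le\min(1/16,M^{-2})$, $\eta\sqrt d\ge1$ and $\kappa\ge2$. The next lemma is proved in Section~\ref{sec:proof-cost}.

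\begin{lemma}\label{lem:cost}
Every list has length at most $10d\Lambda<\kappa^L$. The procedure $\Solve_L(0,\emptyset,\emptyset)$ always answers, and it makes at most $m\kappa(2mN)^L$ subgradient calls.
\end{lemma}

We now specify what an answer approximates. Let $\theta\in[1/2,2]$ be an inverse temperature. It appears only in the analysis and is omitted from the notation. For a positive definite $\Sigma$, let $\mu_{\Sigma,z}$ be the probability measure with density proportional to $\exp\{-\theta U(x)-|x-z|^2_{\Sigma^{-1}}/2\}$, and define
\begin{gather*}
F_\Sigma(z)=-\log\E\,\e^{-\theta U(z+\Sigma^{1/2}G)},\qquad
\bar U_\Sigma(z)=\mu_{\Sigma,z}(U),\\
\W_\Sigma(z)=d+|\nabla F_\Sigma(z)|_\Sigma^2+d^{-1}\mu_{\Sigma,z}(U^2)+\Var_{\mu_{\Sigma,z}}(U).
\end{gather*}
An answer $(p,u)$ stands in for $(\nabla F_\Sigma(z),\bar U_\Sigma(z))$ at $\theta=1$. We do not bound its error in norm, since such errors would accumulate along the chain at the level above. We show instead that it almost satisfies the monotonicity inequality of the convex--concave function $(z,\theta)\mapsto F_\Sigma(z)$, in the spirit of the enlargements of \cite{BIS}. Set
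\[
\gamma_\ell=\frac{4^\ell}{\kappa\eta^2d^2},\qquad
\Theta(u,u')=\{(1+\eta)\theta-1\}u-(\theta-1)u' .
\]
For an answer $(p,u)$ at level $\ell$ and a test point $z'\in\R^d$, write $q=\nabla F_\Sigma(z')$ and define the \emph{defect}
\begin{equation}\label{eq:defect}
\Gamma=\eta|p-q|_\Sigma^2-\ps{p-q}{z-z'}-\Theta\big(u,\bar U_\Sigma(z')\big)-\gamma_\ell|z-z'|_{A_0}^2 .
\end{equation}
By convention $\Gamma=0$ in case of failure. Note that \eqref{eq:defect} involves $\Cc_0$ but not $\Cc$.

\begin{proposition}\label{prop:main}
For all $\ell\le L$, all inputs $(z,\Cc_0,\Cc)$, all $z'\in\R^d$ and all $\theta\in[1/2,2]$, the defect of $\Solve_\ell(z,\Cc_0,\Cc)$ satisfies
\[
\E\,\Gamma_+\le12^{\ell+1}\eta\,\W_\Sigma(z').
\]
\end{proposition}

Section~\ref{sec:proof-main} is devoted to the proof. At the top level we take $z'=z=0$ and choose $\theta$ on either side of $1$. This traps $\hat u_j$ between the mean energies at two nearby temperatures and leads to the following bound, proved in Section~\ref{sec:proof-anneal}.

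\begin{proposition}\label{prop:anneal}
The estimator \eqref{eq:estimator} satisfies $\E|\log\hat V-\log\Vol(K)|\le C\delta\Lambda d$, where $C$ does not depend on $c_1\in(0,1/10]$.
\end{proposition}

Theorem~\ref{thm:upper} is deduced from these statements in Section~\ref{sec:proof-upper}.

\section{A nearly quadratic lower bound}\label{sec:lower}

This section proves Theorem~\ref{thm:lower} and does not depend on the rest of the paper. Let $n=\lfloor d/2\rfloor-1$, $n'=d-1-n$ and $k=\lfloor n/(4\cdot10^6)\rfloor$. Let $a_1,\dots,a_k$ be independent standard Gaussian vectors in $\R^n$. For $t\in\R$ and $H\in\{2,10\}$, define
\begin{align*}
S_t&=\{x\in\R^n:|x|\le1,\ |\ps{a_i}x-t|\le1\text{ for all }i\},\\
K_H&=\{(t,x,y)\in\R\times\R^n\times\R^{n'}:|t|\le H,\ x\in S_t,\ \|y\|_\infty\le1+t/20\}.
\end{align*}
With probability $1-o(1)$, all singular values of the matrix with rows $a_i$ lie in $[\sqrt n/2,2\sqrt n]$. On this event, $3\sqrt d\,K_H$ satisfies \Hyp{H:sandwich}$(6d)$. Also $-K_H\subset3K_H$, which gives \Hyp{H:center}$(3)$. We ignore the common dilation in what follows.

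On the same event there is a vector $v$ with $\ps{a_i}v=1$ for all $i$ and $|v|\le2\sqrt{k/n}\le10^{-3}$. Hence $S_t\supset tv+0.99\,S_0$ for $|t|\le10$. The set $\{(t,x):x\in S_t\}$ is convex and symmetric, so $\Vol(S_t)\le\Vol(S_0)$ by the Brunn--Minkowski inequality. Keeping only $t\in[8,10]$ in $K_{10}$, we get
\[
\frac{\Vol(K_{10})}{\Vol(K_2)}\ge\frac12\,0.99^n\Big(\frac{1.4}{1.1}\Big)^{n'}
\ge\frac12\,1.26^{d/2}>1.05^{2d}
\]
for large $d$. Thus no output is correct for both bodies.

Suppose that the algorithm makes at most $T$ queries, and stop it after $T$ queries on inputs that violate the assumptions. Run it on $K_2$ and on $K_{10}$ with the same random seed. Both outputs are correct with probability at least $1/2-o(1)$. In that case the run on $K_2$ must query a point of $K_{10}\setminus K_2$. Fix a seed for which this last event, called $\mathcal E$, has probability at least $1/3$.

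For each query $(t,x,y)$ of the run on $K_2$, record the least $i$ such that $|\ps{a_i}x-t|>1$, or $0$ if there is none. The resulting transcript $\tau$ determines the run and the event $\mathcal E$. Its entropy is at most $T\log(k+1)$. Each value of $\tau$ corresponds to a product event $\{a_1\in P_1,\dots,a_k\in P_k\}$, so the $a_i$ are independent given $\tau$. Put $\hat a_i=\E[a_i\mid\tau]$. Then
\[
\E\ps{\hat a_i}{\hat a_j}=\E\ps{a_i}{a_j}=0\qquad(i\ne j).
\]
Jensen's inequality gives $\e^{\ps\lambda{\hat a_i}}\le\e^{|\lambda|^2/2}/\mathbb P(G\in P_i)$ for every $\lambda$. Taking $\lambda=\hat a_i$ yields $|\hat a_i|^2\le-2\log\mathbb P(G\in P_i)$. Therefore
\[
\E\Big|\sum_i\hat a_i\Big|^2=\sum_i\E|\hat a_i|^2\le2T\log(k+1).
\]
On $\mathcal E$, the transcript determines a point $x$ with $|x|\le1$ and a number $t$ with $|t|>2$ such that $|\ps{a_i}x-t|\le1$ for all $i$. Then $\operatorname{sign}(t)\ps{\hat a_i}x\ge1$ for all $i$, so $|\sum_i\hat a_i|\ge k$. It follows that $T\ge k^2/\{6\log(k+1)\}$, which proves Theorem~\ref{thm:lower}.\qed

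\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Lemmas~\ref{lem:center} and~\ref{lem:oracle}}\label{sec:proof-reductions}

\begin{proof}[Proof of Lemma~\ref{lem:center}]
Since $M\ge1$, we have $\mathrm B\subset K'\subset R\,\mathrm B$ and $-K'\subset MK'$. The inequality of Milman and Pajor \cite{MP} states that two convex bodies $K_1,K_2$ with barycenter $0$ satisfy
\[
\Vol(K_1)\Vol(K_2)\le\Vol(K_1+K_2)\Vol\big(K_1\cap(-K_2)\big).
\]
Apply it to $K_1=K-b_K$ and $K_2=(4/\epsilon)K_1$. The set $K_3=b_K+(K_1\cap(-K_2))$ is contained in $K$ and has volume at least $(1+\epsilon/4)^{-d}\Vol(K)$. By \Hyp{H:center}, $K_1\subset(1+\varrho)K$. Hence $-K_3\subset-b_K+K_2\subset MK$, so $K_3\subset K'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
For $x=0$ return $0$. Otherwise we may take $|x|=1$ by homogeneity, so $U(x)\ge1/R$. Set $r=\eta/(10R\sqrt d)$ and $a=\beta r^2/(2d)$, and draw $y$ uniformly in $x+[-r,r]^d$. Let $e_i$ be the coordinate vectors. By convexity, $\{U(y+ae_i)-U(y)\}/a$ lies between $\partial_iU(y)$ and $\partial_iU(y+ae_i)$. Since $U$ is $1$-Lipschitz, integration in $y_i$ gives
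\[
\E[\partial_iU(y+ae_i)-\partial_iU(y)]\le a/r .
\]
By Markov's inequality, the vector of difference quotients is within $r/2$ of $\nabla U(y)$ with probability at least $1-\beta$. Evaluate the $d+1$ values of $U$ to accuracy $ar/(4d)$ by bisection. On that event we obtain $\tilde g$ with $|\tilde g-\nabla U(y)|\le r$.

Now $\nabla U(y)\in K^\circ$ and $R^{-1}\mathrm B\subset K^\circ$, so $g=\tilde g/(1+Rr)$ belongs to $K^\circ$. Using $\ps{\nabla U(y)}y=U(y)$, we find
\[
\ps{\tilde g}x\ge U(x)-3r\sqrt d\ge(1-3\eta/10)U(x).
\]
As $Rr\le\eta/10$, this implies \eqref{eq:oracle}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cost}}\label{sec:proof-cost}

Each vector of a list has norm at most $1$ and at least doubles $\det A$. Since $s_L\ge1$, the inequality of arithmetic and geometric means shows that the length $k$ of a list satisfies $2^{k/d}\le1+\sigma^2k/d$. As $\sigma\le Rd\le\e^\Lambda$, this forces $k\le10d\Lambda<\kappa^L$. So $\Solve_L$ cannot fail.

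A failure of $\Try_\ell$ lengthens $\Cc$ by at least $\max(1,\kappa^{\ell-1})$ vectors. Hence one invocation of $\Solve_\ell$ runs at most $\kappa$ batches.

Next consider one invocation of $\Try_\ell$ with $\ell\ge1$. Its calls to $\Solve_{\ell-1}$ share the list $\Cc'$. A batch starts only when $\Cc'$ exceeds $\Cc$ by fewer than $\kappa^{\ell-1}$ vectors, and each unsuccessful batch adds at least $\max(1,\kappa^{\ell-2})$ vectors to $\Cc'$. These calls therefore run at most $\kappa$ unsuccessful batches in total, and at most $N$ successful ones. Thus $\Try_\ell$ invokes $\Try_{\ell-1}$ at most $m(N+\kappa)\le2mN$ times, and the lemma follows.\qed

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:proof-main}

We use three classical facts.
\begin{itemize}
\item Marginals of log-concave functions are log-concave; see \cite{BL}.
\item If $\nu\propto\e^{-V}$ with $\nabla^2V\succ0$, then $\Var_\nu(f)\le\nu(|\nabla f|^2_{(\nabla^2V)^{-1}})$ \cite{BL}. In particular, multiplying a Gaussian density by a log-concave function does not increase its covariance.
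\item Every probability measure $\mu$ has a coupling $(X,X')$ with $\mathcal N(z,\Sigma)$ such that $\E|X-X'|^2_{\Sigma^{-1}}\le2\operatorname{KL}(\mu\,|\,\mathcal N(z,\Sigma))$ \cite{Talagrand}.
\end{itemize}
For $X\sim\mu_{\Sigma,z}$, the first two facts and differentiation under the integral give
\begin{equation}\label{eq:basic}
\nabla F_\Sigma(z)=\Sigma^{-1}(z-\E X),\qquad 0\preceq\nabla^2F_\Sigma\preceq\Sigma^{-1},\qquad
\E|X-z|^2_{\Sigma^{-1}}\le\W_\Sigma(z).
\end{equation}
We also have
\begin{equation}\label{eq:sd}
\{\Var U(X)\}^{1/2}\le\{d+\Var U(X)\}/\sqrt d\le\eta\W_\Sigma(z).
\end{equation}

\begin{lemma}\label{lem:split}
Let $\Sigma=\Sigma'+Q^{-1}$ with $\Sigma'$ and $Q$ positive definite. Let $Y$ have density proportional to $\exp\{-F_{\Sigma'}(y)-|y-z|_Q^2/2\}$ and, given $Y$, let $X\sim\mu_{\Sigma',Y}$. Then $X\sim\mu_{\Sigma,z}$, and
\[
\nabla F_\Sigma(z)=Q(z-\E Y),\qquad\Cov(Y)\preceq Q^{-1},\qquad\E\W_{\Sigma'}(Y)\le2\W_\Sigma(z).
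\]
\end{lemma}

\begin{proof}
The law of $X$ follows by convolving the two Gaussian densities. Likewise $\e^{-F_\Sigma}$ is the convolution of $\e^{-F_{\Sigma'}}$ with $\mathcal N(0,Q^{-1})$. Differentiating one factor or the other gives $\nabla F_\Sigma(z)=Q(z-\E Y)=\E\nabla F_{\Sigma'}(Y)$. The covariance bound holds because $F_{\Sigma'}$ is convex.

With $H=\nabla^2F_{\Sigma'}(Y)$, the Brascamp--Lieb inequality yields
\[
\Cov\{\nabla F_{\Sigma'}(Y)\}\preceq\E[H(H+Q)^{-1}H]\preceq\E H\preceq\Sigma'^{-1}.
\]
Hence $\E|\nabla F_{\Sigma'}(Y)|^2_{\Sigma'}\le d+|\nabla F_\Sigma(z)|_\Sigma^2$. The last two terms of $\W$ are handled by the tower property and the law of total variance.
\end{proof}

From now on fix $\ell$, $z$, $\Cc_0$, $z'$ and $\theta$, and abbreviate
\[
w=z-z',\qquad q=\nabla F_\Sigma(z'),\qquad\bar U=\bar U_\Sigma(z'),\qquad\W=\W_\Sigma(z').
\]
The induction has three parts: the effect of restarting, the bottom level, and one Langevin chain.

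\begin{lemma}\label{lem:select}
Suppose that the defect of $\Try_\ell(z,\Cc_0,\Cc)$ satisfies $\E\Gamma_+\le b$ whenever $\Cc$ exceeds $\Cc_0$ by fewer than $\kappa^\ell$ vectors. Then the defect of $\Solve_\ell(z,\Cc_0,\Cc)$ satisfies $\E\Gamma_+\le3b$ for every $\Cc$.
\end{lemma}

\begin{proof}
Condition on the past at the start of a batch, and let $\alpha$ be the probability that one copy answers. The batch succeeds with probability $\alpha^m$. By independence of the copies, its contribution to $\E\Gamma_+$ is at most $\alpha^{m-1}b\le(2\alpha^m+2^{1-m})b$. At most one batch succeeds, and at most $\kappa\le2^{m-1}$ are run. Summing over the batches gives $2b+b$.
\end{proof}

\begin{lemma}\label{lem:base}
The defect of $\Try_0$ satisfies $\E\Gamma_+\le4\eta\W$.
\end{lemma}

\begin{proof}
Let $x=z+\Sigma^{1/2}G$ be the query point and let $x'=z'+\Sigma^{1/2}G$. Put
\[
H=F_\Sigma(z')-\theta\bar U=\operatorname{KL}\big(\mu_{\Sigma,z'}\,|\,\mathcal N(z',\Sigma)\big)>0 .
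\]
Couple $X\sim\mu_{\Sigma,z'}$ with $G$ so that $\rho=|x'-X|_{\Sigma^{-1}}$ satisfies $\E\rho^2\le2H$. By \eqref{eq:basic}, $|q|_\Sigma^2\le2H$. The variable $\zeta=F_\Sigma(z)-\theta U(x)$ satisfies $\E\zeta_+\le\E\e^\zeta=1$.

If the procedure answers, then $p\in K^\circ$, $|p|_\Sigma^2\le s_0$ and $u=\ps px\ge U(x)/(1+\eta)$. Since $F_\Sigma$ is convex, we get
\begin{align*}
\eta|p-q|_\Sigma^2&\le s_0+H/2,\\
-\ps pw&=\ps p{x'}-u\le U(X)+\sqrt{s_0}\,\rho-u,\\
\ps qw&\le F_\Sigma(z)-F_\Sigma(z')\le\zeta+(1+\eta)\theta u-H-\theta\bar U .
\end{align*}
When these bounds are inserted in \eqref{eq:defect}, the terms in $u$ cancel and
\[
\Gamma\le s_0+(\sqrt{s_0}\,\rho-H/2)+\{U(X)-\bar U\}+\zeta .
\]
The second term is at most $s_0\rho^2/(2H)$. By \eqref{eq:sd}, $\E\Gamma_+\le2s_0+\eta\W+1\le4\eta\W$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\ell\ge1$ and suppose that Proposition~\ref{prop:main} holds at level $\ell-1$. If $\Cc$ exceeds $\Cc_0$ by fewer than $\kappa^\ell$ vectors, then the defect of $\Try_\ell(z,\Cc_0,\Cc)$ satisfies
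\[
\E\Gamma_+\le(2\cdot12^\ell+22)\eta\W .
\]
\end{lemma}

\begin{proof}
Write $s=s_\ell$, $s'=s_{\ell-1}$, $\gamma'=\gamma_{\ell-1}$ and $T=Nh=s\eta^{-3}$. From $A\succeq A_0$, $\kappa\ge2$ and \eqref{eq:large-d},
\begin{equation}\label{eq:order}
\Sigma^{-1}\preceq Q\preceq2\Sigma^{-1}\preceq\Sigma'^{-1},\qquad12\gamma'T\le1 .
\end{equation}
Sums over $t$ run from $0$ to $N-1$ unless stated otherwise. For any sequence $(a_t)$, summation by parts gives
\begin{equation}\label{eq:abel}
\sum_t\omega_t\frac{a_{t+1}-a_t}h=\frac2T(\hat a-a_0),\qquad\text{where }\hat a=\frac1{N+1}\sum_{t=0}^Na_t .
\end{equation}

\emph{Step 1: a stationary comparison process.} Let $B$ be a Brownian motion with $B_{(t+1)h}-B_{th}=\sqrt h\,G_t$, and let
\[
\rmd Y_\tau=-A^{-1}\{\nabla F_{\Sigma'}(Y_\tau)+Q(Y_\tau-z')\}\,\rmd\tau+\sqrt2A^{-1/2}\,\rmd B_\tau .
\]
Here $Y_0$ is independent of everything else and has the law of Lemma~\ref{lem:split} with $z'$ in place of $z$. The drift is Lipschitz, so $Y$ is well defined, stationary and reversible. It is defined on $[0,T]$ even if the procedure fails.

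Let $\Av_t$ denote the average over $\tau\in[th,(t+1)h)$. For $\tau$ in this interval, put $y_t=Y_{th}$ and $\rho_\tau=|Y_\tau-y_t|_{\Sigma'^{-1}}$. For a linear function $f$, the spectral theorem gives $\E\{f(Y_\tau)-f(Y_0)\}^2\le2\tau|\nabla f|^2_{A^{-1}}$. Summing over a basis,
\begin{equation}\label{eq:increment}
\E\rho_\tau^2\le2dh/s'=2\eta^2d .
\end{equation}
In analogy with \eqref{eq:answer}, define
\[
p^\star=\sum_t\omega_t\Big\{Q(z'-\Av_tY)-A_0\frac{y_{t+1}-y_t}h\Big\},\qquad
u^\star=\sum_t\omega_t\Av_t\bar U_{\Sigma'}(Y).
\]

Let $\Gamma_\tau$ be the defect of the $t$-th call to $\Solve_{\ell-1}$ at the test point $Y_\tau$, with $\Gamma_\tau=0$ if that call is not made. Given $Y_0$, $B$ and the earlier calls, the input of this call and the test point are fixed, while the randomness of the call is fresh. The induction hypothesis and Lemma~\ref{lem:split} therefore give
\begin{equation}\label{eq:child}
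\E(\Gamma_\tau)_+\le12^\ell\eta\,\E\W_{\Sigma'}(Y_\tau)\le2\cdot12^\ell\eta\W .
\end{equation}

\emph{Step 2: a pathwise inequality.} In this step assume that the procedure answers. Set
\begin{gather*}
D_t=x_t-y_t-A^{-1}A_0w,\qquad v_t=(D_{t+1}-D_t)/h,\qquad S=\frac1{N+1}\sum_{t=0}^N|D_t|_A^2,\\
E_t=x_t-\Av_tY-w,\qquad r_t=y_t-\Av_tY,\qquad\xi_\tau=p_t-\nabla F_{\Sigma'}(Y_\tau).
\end{gather*}
The noise cancels between \eqref{eq:ula} and the equation for $Y$, so
\begin{equation}\label{eq:dyn}
Av_t=-\Av_t\xi-QE_t,\qquad p-p^\star=-\sum_t\omega_t(QE_t+A_0v_t).
\end{equation}
Take the inner product of the first identity with
\[
x_t-y_t=D_t+A^{-1}A_0w=E_t-r_t+w,
\]
using the first expression against $Av_t$ and the second against $QE_t$. After summation we obtain
\begin{equation}\label{eq:identity}
\ps{p-p^\star}w=\sum_t\omega_t\big\{\Av_t\ps{\xi}{x_t-y_t}+\ps{Av_t}{D_t}+\ps{QE_t}{E_t-r_t}\big\}.
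\end{equation}

We bound the three terms from below. By the definition of $\Gamma_\tau$,
\begin{align*}
\ps{\xi_\tau}{x_t-y_t}+\Theta\big(u_t,\bar U_{\Sigma'}(Y_\tau)\big)
&=\eta|\xi_\tau|^2_{\Sigma'}+\ps{\xi_\tau}{Y_\tau-y_t}-\gamma'|x_t-Y_\tau|_A^2-\Gamma_\tau\\
&\ge\frac\eta2|\xi_\tau|^2_{\Sigma'}-\frac{\rho_\tau^2}{2\eta}
-3\gamma'\big(|D_t|_A^2+|w|_{A_0}^2+s'\rho_\tau^2\big)-\Gamma_\tau ,
\end{align*}
where we used $|A^{-1}A_0w|_A\le|w|_{A_0}$. For the second term,
\[
\ps{Av_t}{D_t}=\frac{|D_{t+1}|_A^2-|D_t|_A^2}{2h}-\frac h2|v_t|_A^2,\qquad
\frac h2|v_t|_A^2\le\eta^2\big(\Av_t|\xi|^2_{\Sigma'}+|E_t|_Q^2\big),
\]
by \eqref{eq:dyn} and \eqref{eq:order}. By \eqref{eq:abel}, the weighted sum of the difference quotients is $(S-|D_0|_A^2)/T$. For the third term,
\[
\ps{QE_t}{E_t-r_t}\ge\tfrac34|E_t|_Q^2-|r_t|_Q^2\ge\tfrac34|E_t|_Q^2-\Av_t\rho^2 .
\]
Insert these bounds in \eqref{eq:identity}. The coefficient of $|\xi|^2_{\Sigma'}$ is nonnegative. Since $\sum_t\omega_t|D_t|_A^2\le2S$, $6\gamma'\le1/(2T)$ and $3\gamma's'\le1$, we arrive at
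\begin{multline}\label{eq:gain}
\ps{p-p^\star}w+\Theta(u,u^\star)\ge\frac12\sum_t\omega_t|E_t|_Q^2+\frac S{2T}-\frac{|D_0|_A^2}T\\
-3\gamma'|w|_{A_0}^2-\sum_t\omega_t\Av_t(\Gamma_\tau+\rho_\tau^2/\eta).
\end{multline}

On the other hand, \eqref{eq:dyn} and \eqref{eq:abel} give
\[
p-q=-Q\sum_t\omega_tE_t-\frac2TA_0(\hat D-D_0)+(p^\star-q).
\]
Using $Q\Sigma Q\preceq2Q$ and $A_0\Sigma A_0\preceq sA$, we deduce
\[
\eta|p-q|_\Sigma^2\le6\eta\sum_t\omega_t|E_t|_Q^2+24\eta^4\,\frac{S+|D_0|_A^2}T+3\eta|p^\star-q|_\Sigma^2 .
\]
The terms in $E_t$ and $S$ are dominated by those in \eqref{eq:gain}. As $\gamma_\ell-3\gamma'\ge\gamma_0$ and $|\theta-1|\le1$,
\begin{multline}\label{eq:pathwise}
\Gamma_+\le\frac{2|D_0|_A^2}T+\sum_t\omega_t\Av_t\big\{(\Gamma_\tau)_++\rho_\tau^2/\eta\big\}+|u^\star-\bar U|\\
+3\eta|p^\star-q|_\Sigma^2+\big(|\ps{p^\star-q}w|-\gamma_0|w|_{A_0}^2\big)_+ .
\end{multline}
The right-hand side is nonnegative, so \eqref{eq:pathwise} also holds when the procedure fails.

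\emph{Step 3: expectations.} Let $\Delta=A-A_0$. The choice of $x_0$ gives $D_0=A^{-1}A_0z'-Y_0$, which does not involve $z$. The nonnegative quadratic function $y\mapsto|y|_\Delta^2+|y-z'|_{A_0}^2$ has Hessian $2A$ and minimizer $A^{-1}A_0z'$. Hence, with $X\sim\mu_{\Sigma',Y_0}$ given $Y_0$,
\[
|D_0|_A^2\le|Y_0|_\Delta^2+|Y_0-z'|_{A_0}^2\le2|X|_\Delta^2+2s'|X-Y_0|^2_{\Sigma'^{-1}}+s|Y_0-z'|_Q^2 .
\]
The matrix $\Delta$ is a sum of fewer than $\kappa^\ell$ terms $gg^{\mathrm T}$ with $g\in K^\circ$. By \Hyp{H:asym}, which is used only here,
\[
\E|X|_\Delta^2\le\kappa^\ell M^2\,\E U(X)^2\le\kappa^\ell M^2d\,\W\le s\eta^{-2}\W .
\]
By \eqref{eq:basic} and Lemma~\ref{lem:split},
\[
\E|X-Y_0|^2_{\Sigma'^{-1}}\le2\W,\qquad\E|Y_0-z'|_Q^2\le d+|q|^2_{Q^{-1}}\le\W .
\]
Thus $2\E|D_0|_A^2/T\le6\eta\W$.

Next, $\bar U_{\Sigma'}(Y_0)=\E[U(X)\mid Y_0]$. Stationarity and \eqref{eq:sd} give $\E|u^\star-\bar U|\le\eta\W$.

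Finally, Lemma~\ref{lem:split} and \eqref{eq:abel} show that
\[
p^\star-q=-Q\sum_t\omega_t\Av_t(Y-\E Y_0)-\frac2TA_0(\hat y-y_0).
\]
Since $\Cov(Y_\tau)\preceq Q^{-1}$, Minkowski's inequality gives, for every vector $a$,
\[
\{\E\ps{p^\star-q}a^2\}^{1/2}\le|a|_Q+\frac4T|A_0a|_{Q^{-1}}
\le(\sqrt2+4\eta^3)|a|_{\Sigma^{-1}}\le2|a|_{\Sigma^{-1}} .
\]
It follows that $\E|p^\star-q|_\Sigma^2\le4d$ and $\E\ps{p^\star-q}w^2\le4|w|_{A_0}^2/s$. Because $(x-b)_+\le x^2/(4b)$ for $b>0$, the last term of \eqref{eq:pathwise} has mean at most $1/(s\gamma_0)\le1/(s_1\gamma_0)=\eta d$.

Together with \eqref{eq:increment} and \eqref{eq:child}, these estimates bound the mean of \eqref{eq:pathwise} by $(6+2\cdot12^\ell+2+1+12+1)\eta\W$.
\end{proof}

Lemmas~\ref{lem:select} and~\ref{lem:base} prove Proposition~\ref{prop:main} for $\ell=0$. For $\ell\ge1$ we have $3(2\cdot12^\ell+22)\le12^{\ell+1}$, so Lemmas~\ref{lem:select} and~\ref{lem:step} complete the induction.\qed

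\subsection{Proof of Proposition~\ref{prop:anneal}}\label{sec:proof-anneal}

Let $\phi(\sigma)=-\log\E\,\e^{-\sigma U(G)}$, and put $I_j=\phi(\sigma_{j+1})-\phi(\sigma_j)$ for every integer $j$.

Fix $j$ and write $\sigma=\sigma_j$. At the top level $\Sigma=\sigma^2\Id$. Let $\psi(\theta)=\bar U_\Sigma(0)$. By homogeneity, $F_\Sigma(0)=\phi(\theta\sigma)$. Hence $\psi(\theta)=\partial_\theta\phi(\theta\sigma)$ and $\psi'(\theta)=-\Var_{\mu_{\Sigma,0}}(U)$. Integration by parts and $\ps{\nabla U(x)}x=U(x)$ give
\[
\theta\psi(\theta)+\sigma^{-2}\mu_{\Sigma,0}(|\cdot|^2)=d .
\]
Consequently $0\le I_j\le\delta d$. Moreover, for $\theta\in[1/2,2]$, we have $0\le\psi(\theta)\le2d$ and $|\nabla F_\Sigma(0)|_\Sigma^2\le d$.

Now let $0\le j<J$. By the mean value theorem, there are $\theta_+\in[\e^\delta,\e^{2\delta}]$ and $\theta_-\in[\e^{-2\delta},\e^{-\delta}]$ at which $-\psi'\le4d/\delta$. At these two values $\W_\Sigma(0)\le14d/\delta$. Proposition~\ref{prop:main} with $z=z'=0$ and the choice of $\eta$ give
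\[
\E\big\{-\Theta(\hat u_j,\psi(\theta_\pm))\big\}_+\le14\delta^2d .
\]
The coefficient $(1+\eta)\theta_\pm-1$ of $\hat u_j$ has sign $\pm$ and absolute value at least $\delta/4$. It differs from $\theta_\pm-1$ by at most $2\eta\le\delta^3$. Dividing by it,
\[
\E\{\psi(\theta_+)-\hat u_j\}_++\E\{\hat u_j-\psi(\theta_-)\}_+\le C\delta d .
\]
Since $\psi$ is nonincreasing,
\[
I_{j+2}=\int_{\e^{2\delta}}^{\e^{3\delta}}\psi\le\delta\psi(\theta_+)+C\delta^2d,\qquad
I_{j-3}=\int_{\e^{-3\delta}}^{\e^{-2\delta}}\psi\ge\delta\psi(\theta_-)-C\delta^2d .
\]
Therefore $\E(I_{j+2}-\delta\hat u_j)_++\E(\delta\hat u_j-I_{j-3})_+\le C\delta^2d$. Sum over $j$. Shifting the index by at most $3$ changes $\sum_jI_j$ by at most $3\delta d$, and $J\delta\le2\Lambda$. We conclude that
\begin{equation}\label{eq:TI}
\E\Big|\delta\sum_{j=0}^{J-1}\hat u_j-\phi(\sigma_J)+\phi(\sigma_0)\Big|\le C\delta\Lambda d .
\end{equation}

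It remains to treat the two endpoints. By Jensen's inequality, $0\le\phi(\sigma_0)\le\E|G|/d\le1$. Next, $\int\e^{-U}=d!\Vol(K)$, and under the density proportional to $\e^{-U}$ the variable $U$ has the Gamma law of shape $d$. The mean of $|x|^2$ under this density is thus at most $R^2d(d+1)\le2\sigma_J^2$. A second use of Jensen's inequality gives
\[
\e^{-1}d!\Vol(K)\le(2\pi\sigma_J^2)^{d/2}\e^{-\phi(\sigma_J)}\le d!\Vol(K).
\]
Since $\delta d\ge1$, these bounds and \eqref{eq:TI} prove the proposition.\qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:proof-upper}

Take $M$ and $K'$ from Lemma~\ref{lem:center}, and write $P=2^L(1+\varrho)\Lambda/\epsilon$. Then $\eta^{-1}$, $J$ and $m$ are at most $P^C$, and $\kappa\le2(10d\Lambda)^{1/L}$.

Suppose first that \eqref{eq:large-d} fails. Then $d^{1/L}\le30\cdot8^L\Lambda\eta^{-4}$, so $d\le P^{CL}$. Under \Hyp{H:sandwich}$(R)$, the polynomial-time algorithm of \cite{LV} estimates $\Vol(K)$ within a factor $1+\epsilon$, with probability at least $3/4$, using at most $Cd^4(\Lambda/\epsilon)^C\le P^{CL}$ queries.

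Suppose now that \eqref{eq:large-d} holds, and run our algorithm on $K'$. A query to $K'$ costs two queries to $K$. By Lemma~\ref{lem:cost}, the number of subgradient calls is at most
\[
N_{\mathrm{tot}}=Jm\kappa(2m\kappa\eta^{-5})^L\le d^{1+1/L}P^{CL}.
\]
Implement each call by Lemma~\ref{lem:oracle} with $\beta=1/(8N_{\mathrm{tot}})$. This gives \eqref{eq:bound}. The remaining work consists of polynomially many operations on $d\times d$ matrices per call.

For the analysis, replace every reply that violates \eqref{eq:oracle} by an exact subgradient. This changes the run with probability at most $1/8$, and on that event the output may be arbitrary. For the modified run, Proposition~\ref{prop:anneal} and Markov's inequality give $|\log\hat V-\log\Vol(K')|\le\epsilon d/4$ with probability at least $7/8$, provided $c_1$ is small enough. By Lemma~\ref{lem:center}, with probability at least $3/4$,
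\[
|\log\hat V-\log\Vol(K)|\le\epsilon d/2\le d\log(1+\epsilon),
\]
which is \eqref{eq:goal}.\qed

\end{document}
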